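\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CT}{\mathcal T}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Perpendicular noise reveals curvature:\\ minimax estimation of the manifold in nonlinear index models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a nonlinear index model the response depends on the features only through their projection onto an unknown $d$-dimensional manifold, and the features are spread around this manifold in all normal directions. The accepted minimax rate for estimating the manifold from $N$ such points, due to Genovese, Perone-Pacifico, Verdinelli and Wasserman, is $N^{-2/(d+2)}$. We show that this is not the minimax rate of their model. Up to logarithmic factors, the correct rate is $N^{-4/(d+4)}\vee N^{-2/d}$ in Hausdorff distance, and $N^{-3/(d+4)}\vee N^{-1/d}$ for the tangent field. Perpendicular noise of any size below the reach therefore costs nothing in the exponent when $d\ge4$, and nothing for tangents when $d\ge2$. Both rates are attained in polynomial time, with constants polynomial in the ambient dimension. As a consequence, for $d\geq 2$, regression with an arbitrary H\"older link attains the rate that is optimal when the manifold is known.
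\end{abstract}

\section{Introduction}

A function of many variables can be learned from few samples only if it has some structure. One such structure is the nonlinear index model
\begin{equation}\label{eq:index}
Y=f(X)+\varepsilon,\qquad f(X)=g(\pi(X)),
\end{equation}
where $\pi$ is the nearest-point projection onto an unknown $d$-dimensional manifold $M\subset\R^D$. For a curve $M$ and a monotone link $g$, this is the nonlinear single index model of Kereta, Klock and Naumova \cite{KKN}. The features need not be close to $M$, so the main difficulty is to find $\pi$, or equivalently $M$ and its tangent field.

The standard model for features spread around a manifold is the \emph{perpendicular noise model}
\begin{equation}\label{eq:model}
X=V+W,\qquad V\in M,\qquad W\mid V\ \text{ uniform on the ball of radius $\sigma$ in }(T_VM)^\perp,
\end{equation}
where $\sigma$ is fixed and smaller than the reach of $M$. Genovese, Perone-Pacifico, Verdinelli and Wasserman \cite{GPVWa} state that the minimax Hausdorff rate in this model is $N^{-2/(d+2)}$, up to a logarithm, and they ask for a tractable estimator that attains the optimal rate. In \cite[Section 4.1]{KKN} this rate and this question are singled out as the geometric counterpart of estimating $f$ from noisy responses. The synthetic experiments of \cite{KKN} use the same noise law.

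We show that $M$ can be estimated polynomially faster than $N^{-2/(d+2)}$, in every dimension, and we determine the correct exponent. The reason is that \eqref{eq:model} does not produce the uniform distribution on the tube around $M$. Normals crowd together on the concave side of $M$, so the density of $X$ records the curvature. The lower bound in \cite{GPVWa} compares uniform distributions on two tubes, and so misses this information. Table \ref{tab:rates} lists the resulting exponents.

\begin{table}[ht]
\centering\small
\begin{tabular}{llccccc}
\toprule
& & $d=1$ & $d=2$ & $d=3$ & $d=4$ & $d\ge4$\\\midrule
manifold & stated in \cite{GPVWa} & $2/3$ & $1/2$ & $2/5$ & $1/3$ & $2/(d+2)$\\
& this paper & $4/5$ & $2/3$ & $4/7$ & $1/2$ & $2/d$\\
& without noise & $2$ & $1$ & $2/3$ & $1/2$ & $2/d$\\\midrule
tangents & this paper & $3/5$ & $1/2$ & $1/3$ & $1/4$ & $1/d$\\
& without noise & $1$ & $1/2$ & $1/3$ & $1/4$ & $1/d$\\\bottomrule
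\end{tabular}
\caption{Exponents $a$ in the minimax rate $N^{-a}$, up to logarithmic factors.}\label{tab:rates}
\end{table}

\paragraph{Related work.}
Three lines of research are close to ours.

\emph{Manifold estimation.} Without noise, the minimax rates are $(\log N/N)^{2/d}$ for the manifold and, up to a logarithm, $N^{-1/d}$ for the tangents \cite{GPVWb,KZ,AL}. Under additive Gaussian noise the rate is logarithmic \cite{GPVWb}. Aamari and Levrard \cite{AL} allow arbitrary centered perpendicular noise, and Puchkin and Spokoiny \cite{PS} allow nearly perpendicular noise. Their lower bounds concern larger classes than \eqref{eq:model}, and their upper bounds need noise that vanishes as $N$ grows. Aizenbud and Sober \cite{AS} treat the uniform distribution on a tube of fixed radius, which has to be smaller than the reach by a factor $\sqrt{D\log D}$. For $C^2$ manifolds they obtain the pointwise rate $N^{-2/(d+4)}$.

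\emph{Nonlinear index models.} The estimator of \cite{KKN} remains biased when the curve is not straight and the responses are noisy. Wu and Maggioni \cite{WM24} obtain the one-dimensional rate down to a saturation level. In \cite{WM26} they remove the saturation and treat manifolds of any dimension, with tangent error $N^{-2/(d+4)}$. They need at least $d$ responses, a smooth link whose differential has full rank outside finitely many points, and a tube radius below $2/3$ of the reach. Their designs are more general than \eqref{eq:model}, whereas we learn the geometry without any responses. Saidi and Kuchibhotla \cite{SK} remark that assumptions on the features can turn an index problem into one of manifold learning.

\emph{Curvature and density.} The Jacobian of the normal bundle goes back to Weyl \cite{Weyl}. Duchamp and Stuetzle \cite{DS} used it to derive a differential equation for the principal curves of \cite{HS}, which relates curvature to the transverse moments of the density. This is the closest precursor of our main idea. For small Gaussian noise, curvature is extracted from the density in \cite{LY,CLY}. We know of no earlier work in which this effect is shown to change a minimax rate.

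\paragraph{Main idea and estimation procedure.}
We first argue heuristically. Write $M$ locally as the graph of a function $\phi$ over a tangent plane, with tangential coordinate $u$ and normal coordinate $z$. A point that leaves $M$ at $(t,\phi(t))$ and rises to height $z$ lands at $u\approx t-\nabla\phi(t)^\top z$. If $V$ is uniform, the density of $X$ is therefore proportional to
\[
1+\ip{z}{\Delta\phi(u)}+O(|z|^2).
\]
The \emph{interior} of the tube thus provides noisy observations of the Laplacian of $\phi$. Integrating twice recovers the component of $\phi$ at scale $r$ with error $r^2(Nr^d)^{-1/2}$. The \emph{edge} of the tube provides the average of $\phi$ over a ball of radius $H$ with error $(NH^d)^{-1}$. The two errors agree at $r=H=N^{-1/(d+4)}$, where they equal $N^{-4/(d+4)}$. Scales below $N^{-1/d}$ cannot be resolved, and they contribute $N^{-2/d}$.

The obstacle is that the term $O(|z|^2)$ is not small. The noise is comparable to the reach, and the curvature is only bounded, so it may oscillate at every scale. In high dimension we also cannot keep just the samples with small $|z|$, since there are almost none. We combine two devices. First, we subtract from each statistic the value it would have under a pilot estimate, which makes the nonlinear remainder proportional to the error of the pilot. Second, we extrapolate to $z=0$ with signed weights, which makes the constant of proportionality small. Each round then halves the error.

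Refining a pilot in adapted neighborhoods is the structural adaptation of \cite{HJS}, used for manifolds in \cite{PS,AS}. Extrapolating to zero noise is Richardson's device, familiar in statistics from \cite{CS}.

\paragraph{Computational complexity.}
For fixed $d$, noise level and density bounds, the estimator takes a number of arithmetic operations that is polynomial in $N$ and $D$. It computes smallest enclosing balls, sample averages, minimizers of convex functions and integrals of bounded functions. We have not optimized the degree of the polynomial, and we have not implemented the method.

\paragraph{Contributions and organization of the paper.}
Section \ref{sec:model} sets out the model. Section \ref{sec:geometry} contains the main results: a polynomial-time estimator (Theorem \ref{thm:upper}) and matching lower bounds (Theorem \ref{thm:lower}). Together they correct the rate of \cite{GPVWa} and answer the computational question posed there, at the corrected rate. Section \ref{sec:function} applies them to \eqref{eq:index}. The technical proofs are in the Appendix.

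\paragraph{General notation.}
We write $k=D-d$ and $L=\log N$, with $N\ge3$. The Euclidean norm is $|\cdot|$, the operator norm is $\|\cdot\|$, and $\dH$ is the Hausdorff distance. The unit ball of $\R^k$ has volume $\omega_k$, and $B(r)=B(0,r)$. The orthogonal projections onto a subspace $T$ and onto $T_pM$ are $P_T$ and $P_p$. For $\phi:\R^d\to\R^k$, $\nabla\phi$ is a $k\times d$ matrix and $\|\nabla^2\phi\|=\sup_{|e|=1}|\nabla^2\phi[e,e]|$.

Constants $c,C$, including those in $O(\cdot)$, depend only on $d$ and on the parameters $\sigma,\Lambda$ below. In particular they do not depend on $D$. A quantity is \emph{moderate} if it lies between $1$ and $(DL)^C$.

\section{Theoretical framework}\label{sec:model}

\paragraph{Regularity assumption for $M$.}
We choose the unit of length so that the lower bound on the reach \cite{Fed} equals one.
\begin{enumerate}[label=(A\arabic*)]
\item $M\subset\R^D$ is a compact $C^2$ submanifold without boundary, of dimension $1\le d<D$ and with reach at least $1$.
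\end{enumerate}

\paragraph{Distributional assumptions.}
We observe $N$ independent copies of $X=V+W$.
\begin{enumerate}[label=(A\arabic*),start=2]
\item $V$ has a density $\rho$ on $M$ with $\Lambda^{-1}\le\rho\le\Lambda$. It is the restriction of a $C^2$ function on $\R^D$ whose gradient and Hessian have norm at most $\Lambda$.
\item Given $V$, the vector $W$ is uniform on the ball of radius $\sigma$ in $(T_VM)^\perp$, where $0<\sigma<1$.
\end{enumerate}
Let $\CQ$ be the resulting class of distributions. Estimators may use $d,\sigma,\Lambda$, but not $M$ or $\rho$. The model of \cite[Section 2]{GPVWa} is the case of constant $\rho$ with $M$ inside a fixed compact set. It is contained in $\CQ$ for a suitable $\Lambda$.

The support of $X$ is the tube $\CT=\{x:\dist(x,M)\le\sigma\}$, and $\pi(X)=V$. Let $S_{p,w}$ be the shape operator at $p$ in the normal direction $w$, so that $\|S_{p,w}\|\le|w|$. By Weyl's formula the Lebesgue density of $X$ is
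\begin{equation}\label{eq:density}
q(p+w)=\frac{\rho(p)}{\omega_k\sigma^k\det(I-S_{p,w})},\qquad\text{and hence}\qquad c\le\omega_k\sigma^k q\le C\ \text{ on }\CT.
\end{equation}
The determinant in \eqref{eq:density} is the source of the faster rates.

\section{Learning the manifold and its tangent field}\label{sec:geometry}

Define
\[
\bar\eta_N=N^{-\frac4{d+4}}\vee N^{-\frac2d},\qquad \bar\alpha_N=N^{-\frac3{d+4}}\vee N^{-\frac1d}.
\]

\begin{theorem}\label{thm:upper}
There are a constant $A=A(d,\sigma,\Lambda)$ and a randomized algorithm with the following property. Let (A1)--(A3) hold and let $N\ge(D\log N)^A$. In at most $N^A$ arithmetic operations, the algorithm returns a finite set $\hat M$ and rank-$d$ orthogonal projections $\hat P_y$, $y\in\hat M$. With probability at least $1-N^{-2}$,
\[
\dH(\hat M,M)\le\eta_N:=(D\log N)^A\,\bar\eta_N,\qquad
\max_{y\in\hat M}\|\hat P_y-P_{\pi(y)}\|\le\alpha_N:=(D\log N)^A\,\bar\alpha_N.
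\]
\end{theorem}

Let $\hat P(x)$ be the projection attached to the point of $\hat M$ nearest to $x$. On the same event, $\sup_{p\in M}\|\hat P(p)-P_p\|\le C\alpha_N$. Neither exponent can be improved.

\begin{theorem}\label{thm:lower}
Let $\Lambda\ge\Lambda_0(d)$. There is $c'=c'(d,D,\sigma)>0$ such that, for all large $N$,
\[
\inf_{\hat M}\sup_{\CQ}\E\,\dH(\hat M,M)\ge c'\bar\eta_N,\qquad
\inf_{\hat P}\sup_{\CQ}\E\sup_{p\in M}\|\hat P(p)-P_p\|\ge c'\bar\alpha_N.
\]
This remains true if $\rho$ is constant and $M$ lies in a ball of radius $\Lambda_0(d)$.
\end{theorem}

\begin{remark}[Relation to \cite{GPVWa}]\label{rem:gpvw}
In the class of \cite{GPVWa}, replace $\hat M$ by a nearly closest manifold of that class. This gives a manifold-valued estimator with expected loss $O(\eta_N)$, which contradicts the lower bound $N^{-2/(d+2)}$ of \cite[Theorem 1]{GPVWa}.

The discrepancy can be located. The proof in \cite[Section 3.2]{GPVWa} compares a flat piece with a bump of height $\eta$ and width of order $\sqrt\eta$. It takes the two distributions to be uniform on the tubes, so that their total variation distance is $O(\eta^{1+d/2})$. The uniform law on the second tube is not of the form \eqref{eq:model}. The bump has curvature of order one, so by \eqref{eq:density} the true densities differ by a constant factor on a set of mass $\asymp\eta^{d/2}$. The argument of \cite{GPVWa} does apply to uniform distributions on tubes, and their upper bound is not contradicted.
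\end{remark}

\subsection*{The estimator}
Put $J=\lceil\log_2N\rceil$, $n=\lfloor N/(2J)\rfloor$ and $H=n^{-1/(d+4)}$. There are three steps.
\begin{enumerate}[label=\underline{\textsf{Step} \arabic*},leftmargin=4em]
\item Use half of the sample to locate $M$ with an error slightly below $H^2$.
\item Around each point found, write $M$ as the graph of a function $\phi$ and form a pilot for $\phi$.
\item Refine the pilot $J$ times, each time with $n$ fresh samples.
\end{enumerate}
Step 1 does not use the determinant in \eqref{eq:density}, and a suboptimal rate suffices for it.

\begin{proposition}\label{prop:coarse}
Let $N^{-1}\le\eta\le c$ and $D\le N$. From $(DL)^C\eta^{-1-d/2}$ samples one can compute, in $N^C$ operations, a finite set $M'$ such that $\dH(M',M)\le\eta$ with probability at least $1-N^{-3}$.
\end{proposition}

A \emph{$\theta$-chart} consists of a point $a$ and a $d$-dimensional subspace $T$ such that $|a-p|\le\theta^2$ and $\|P_T-P_p\|\le\theta$ for some $p\in M$. In a chart we write $x=a+(u,z)$ with $u\in T\cong\R^d$ and $z\in T^\perp\cong\R^k$. Near $a$, the manifold is the graph $\Phi(t)=(t,\phi(t))$ of a function $\phi$ (Lemma \ref{lem:geo}). We call a $C^2$ function $\hat\phi$ an \emph{$(\eta,\alpha)$-pilot} on a ball if, on that ball,
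\[
|\hat\phi-\phi|\le\eta,\qquad\|\nabla\hat\phi-\nabla\phi\|\le\alpha,\qquad\|\nabla^2\hat\phi\|\le\sigma^{-1/4}.
\]
The next proposition is the core of the paper.

\begin{proposition}\label{prop:refine}
Fix a constant $C'$. There are a constant $C_*\ge 1$ and moderate quantities $h/H$, $1/\kappa$ and $\Omega$ such that the following holds if $N\ge(DL)^A$ with $A$ large. Put $R=(J+1)C_*h$ and assume
\begin{equation}\label{eq:adm}
\eta\ge\Omega H^4,\qquad\alpha\ge\Omega n^{-1/d},\qquad\alpha^2\le\kappa\eta,\qquad\eta\le H\alpha.
\end{equation}
Suppose we are given an $H$-chart, an $(\eta,\alpha)$-pilot on $B(R')$ with $2C_*h\le R'\le R$, and $n$ fresh samples. Then we can compute, in $N^C$ operations, a function that is an $(\eta/2,\alpha/2)$-pilot on $B(R'-C_*h)$ with probability at least $1-N^{-C'}$.
\end{proposition}

Here and below, taking $A$ large makes the product of a moderate quantity and a fixed negative power of $N$ as small as we wish.

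\begin{proof}[Proof of Theorem \ref{thm:upper}]
Apply Proposition \ref{prop:coarse} with accuracy $\eta'=c\kappa^2H^2$. This needs at most $(DL)^CN^{(d+2)/(d+4)}\le N/2$ samples. By Lemma \ref{lem:geo}(d), each $a\in M'$ is the origin of a computable $H$-chart.

Fix such a chart. For $t\in B(2R)$, take the point of $M'\cap B(a,4R)$ whose $u$-coordinate is nearest to $t$. Its $z$-coordinate is within $3\eta'$ of $\phi(t)$. Convolve this function of $t$ with a smooth even probability density supported in $B(\ell_0)$, where $\ell_0=\kappa H/4$. The result has error at most $3\eta'+\ell_0^2$, gradient error at most $C\eta'/\ell_0+2\ell_0$, and Hessian at most $1+CR+C\eta'/\ell_0^2$. If the constant in $\eta'$ is small, it is a $(\kappa H^2,\kappa H)$-pilot on $B(R)$.

Now put
\begin{gather*}
\eta_*=\Omega H^4\vee\kappa^{-1}\Omega^2n^{-2/d},\qquad \alpha_*=\Omega n^{-1/d}\vee\eta_*/H,\\
\eta^{(j)}=2^{-j}\kappa H^2\vee\eta_*,\qquad\alpha^{(j)}=2^{-j}\kappa H\vee\alpha_*.
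\end{gather*}
For large $A$ we have $\eta_*\le\kappa H^2$, and hence $\alpha_*^2\le\kappa\eta_*$. Every pair $(\eta^{(j)},\alpha^{(j)})$ therefore satisfies \eqref{eq:adm}. After $J$ applications of Proposition \ref{prop:refine} we have an $(\eta_*,\alpha_*)$-pilot on $B(H)$. There are at most $N^C$ charts, so for large $C'$ this succeeds in all of them with the required probability.

Let $\hat M$ consist of the points $(t,\hat\phi(t))$ of all charts, with $t$ in an $\eta_*$-dense finite subset of $B(H)$. Let $\hat P_y$ project onto the tangent plane of the pilot. Every point of $M$ lies over $B(H)$ in some chart, so the errors are at most $C\eta_*$ and $C\alpha_*$. Since $n^{-2/d}/H\le n^{-1/d}$, these are at most moderate multiples of $\bar\eta_N$ and $\bar\alpha_N$.
\end{proof}

\section{Function estimation}\label{sec:function}

We return to \eqref{eq:index}. Assume that $|g|\le1$ and $|g(p)-g(q)|\le|p-q|^\beta$ for some $\beta\in(0,1]$, that $\E[\varepsilon\mid X]=0$, and that $\E[\varepsilon^2\mid X]\le\varsigma^2\le1$. We do not assume that $g$ is monotone or that its gradient is nondegenerate.

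From $N$ unlabeled samples compute the output of Theorem \ref{thm:upper}, and set
\[
\hat\pi(x)\in\operatorname*{argmin}\big\{|\hat P_y(x-y)|:\ y\in\hat M,\ |x-y|\le\sqrt\sigma\big\}.
\]
This is the localized proxy metric of \cite{KKN}, with the new tangent field. Take a maximal $b$-separated subset $\{y_j\}$ of $\hat M$, and assign $x$ to the $y_j$ nearest to $\hat\pi(x)$. Given $N$ further labeled samples, let $\hat f$ be the average response in each cell, clipped to $[-1,1]$. Put $\hat f=0$ on empty cells and wherever $\hat\pi$ is undefined.

\begin{theorem}\label{thm:regression}
Under the conditions of Theorem \ref{thm:upper}, let $b=C\alpha_N\vee(\varsigma^2/N)^{1/(2\beta+d)}$ with $C$ large. Then, at an independent copy $X$,
\[
\E|\hat f(X)-f(X)|^2\le C\Big(\frac{\varsigma^2}N\Big)^{\frac{2\beta}{2\beta+d}}+C\alpha_N^{2\beta}.
\]
\end{theorem}

\begin{proof}
The claim is trivial unless $\alpha_N\le c$. Since $N^{-2}\le\alpha_N^{2\beta}$, we may work on the event of Theorem \ref{thm:upper}. Let $x\in\CT$. A point of $\hat M$ within $\eta_N\le\alpha_N$ of $\pi(x)$ is feasible in the definition of $\hat\pi(x)$ and has objective value at most $C\alpha_N$. Hence $q=\pi(\hat\pi(x))$ satisfies $|P_q(x-q)|\le C\alpha_N$, and Lemma \ref{lem:geo}(a) gives $|\hat\pi(x)-\pi(x)|\le C\alpha_N$.

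The $j$-th cell thus lies between $\{|\pi(x)-y_j|\le b/4\}$ and $\{|\pi(x)-y_j|\le2b\}$. Its probability is at least $cb^d$, and $f$ oscillates on it by at most $Cb^\beta$. The number $N_j$ of labeled samples in a cell of probability $p_j$ satisfies $\E[N_j^{-1};N_j>0]\le2/(Np_j)$. So the risk is at most $Cb^{2\beta}+C\varsigma^2/(Nb^d)+e^{-cNb^d}$. The last term is at most $N^{-2}$ because $b\ge CLN^{-1/d}$.
\end{proof}

\begin{remark}[Special cases of Theorem \ref{thm:regression}]
The first term is the minimax rate for a known manifold \cite{GKKW}. It contains neither a logarithm nor $D$.
\begin{itemize}
\item[$d\ge2$:] The second term is a moderate multiple of $N^{-2\beta/d}$, the rate for a known manifold and noiseless responses. Not knowing $M$ costs nothing in the exponent, for any $\beta$ and any $\varsigma$.
\item[$d=1$:] The second term is a moderate multiple of $N^{-6\beta/5}$. It is of lower order when $\varsigma>0$ is fixed and $\beta>1/3$, which includes Lipschitz links.
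\end{itemize}
\end{remark}

\section{Conclusions}
We have determined, up to logarithmic factors, the minimax rates for a manifold and its tangent field under perpendicular noise, and we have attained them in polynomial time. The noise hides the position of the manifold but exposes its Laplacian. In high intrinsic dimension the second effect fully makes up for the first.

Several questions remain. We do not know the exact powers of $\log N$ and $D$. Our manifolds have no boundary, and $\sigma$ is known. Finally, we use the noise law (A3), which is stronger than the centering condition $\E[W\mid V]=0$ of \cite{KKN}. Curvature also enters the density under centering alone, but principal curves need not be unique \cite{DS}, so responses would then be needed to identify $M$.

\appendix
\section{Appendix}
The quoted results (R1)--(R6) are stated in Section \ref{sec:ref}. We write $\sigma'=\sqrt\sigma\in(\sigma,1)$.

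\subsection{Auxiliary results}

\begin{lemma}\label{lem:geo}
Let (A1) hold and let $\theta,\eta\le c$.
\begin{enumerate}[label=(\alph*)]
\item If $x\in\CT$, $q\in M$ and $|x-q|\le(1+\sigma')/2$, then
\[|\pi(x)-q|\le C|P_q(x-q)|,\qquad|x-q|^2\le\sigma^2+C|P_q(x-q)|^2.\]
\item In a $\theta$-chart there is a $C^2$ function $\phi$ on $B(c)$ whose graph lies in $M$ and contains $M\cap B(a,c)$. It satisfies
\[|\phi(t)|\le C(\theta+|t|)^2,\qquad\|\nabla\phi(t)\|\le C(\theta+|t|),\qquad\|\nabla^2\phi(t)\|\le1+C(\theta+|t|).\]
\item In a $\theta$-chart, if $x\in\CT$, $|u|\le c$ and $|z|\le\sigma'$, then $\pi(x)=\Phi(t)$ with $|t|\le C(|u|+\theta)$.
\item Given a finite set $M'$ with $\dH(M',M)\le\eta$ and a point $a\in M'$, one can compute $T$ with $\|P_T-P_{\pi(a)}\|\le C\sqrt\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (R1), the point $x-P_q(x-q)$ projects to $q$, and the Lipschitz property of $\pi$ gives the first bound. With $p=\pi(x)$, (R1) also gives
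\[|x-q|^2=|x-p|^2+2\ip{x-p}{p-q}+|p-q|^2\le\sigma^2+2|p-q|^2.\]

(b) By (R1) and (R2), all tangents and secants of $M\cap B(p,r)$ make an angle at most $C(\theta+r)$ with $T$. For a small constant $r$, the projection onto $T$ is therefore an injective local diffeomorphism there, with a Lipschitz inverse. Since $M$ is compact and has no boundary, the image contains a ball of radius $c$. The angle bound gives the estimate for $\nabla\phi$, and integration gives the one for $\phi$. The second fundamental form in the direction $(e,\nabla\phi\,e)$ is the normal part of $(0,\nabla^2\phi[e,e])$. So (R2) yields $\|\nabla^2\phi\|\le(1+\|\nabla\phi\|^2)^{3/2}$.

(c) Apply (a) with $q=p$.

(d) The vectors $y-a$ with $y\in M'\cap B(a,\sqrt\eta)$ lie within $C\eta$ of $T_{\pi(a)}M$. Every point of that space with norm at most $\sqrt\eta/2$ is within $C\eta$ of one of them. Select $d$ of these vectors, each farthest from the span of its predecessors. Each such distance is at least $\sqrt\eta/4$, so the matrix they form has smallest singular value at least $c\sqrt\eta$. This matrix is within $C\eta$ of one whose range lies in $T_{\pi(a)}M$. Let $T$ be its range.
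\end{proof}

By (b) and (A2), $cr^d\le\PP(|V-p|\le r)\le Cr^d$ for $p\in M$ and $r\le c$. In particular, $M$ is covered by $Cr^{-d}$ balls of radius $r$.

\subsection{Initial estimate: proof of Proposition \ref{prop:coarse}}

We use the median trick \cite{NY}. Suppose that a procedure lands within $\eta$ of its target with probability at least $0.7$. Run it on $CL$ disjoint batches, and keep an output that is within $2\eta$ of more than half of the outputs. It is within $3\eta$ of the target, except with probability $N^{-C'}$, where $C'$ is any prescribed constant.

\paragraph{Constant accuracy.}
Let $\epsilon_0$ be any small constant. We obtain Hausdorff error $10\epsilon_0$, with probability $0.7$, from a constant number of samples.

Assume first that $k\ge k_1$, where $k_1$ is a large constant. With probability $0.9$, every ball of radius $\epsilon_0$ centered on $M$ contains more than $1+\epsilon_0^{-2}$ of the $V_j$. Also $\E[\ip Wv^2\mid V]\le|v|^2/k$, and $|W|\to\sigma$ in probability as $k\to\infty$. So with probability $0.9$, for all $i\ne j$,
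\[
\big||W_i|^2-\sigma^2\big|\le\epsilon_0^2,\qquad|\ip{W_i}{W_j}|\le\epsilon_0^2,\qquad|\ip{W_i}{V_j-V_i}|\le\epsilon_0|V_j-V_i|.
\]
Then the set $\{j\ne i:|X_i-X_j|^2\le2\sigma^2+9\epsilon_0^2\}$ contains all $j\neq i$ with $|V_i-V_j|\le\epsilon_0$, and only $j$ with $|V_i-V_j|\le7\epsilon_0$. The average of the $W_j$ over this set has squared norm at most $2\epsilon_0^2$. So the average of the $X_j$ is within $9\epsilon_0$ of $V_i$. We return these averages.

If $k<k_1$, then $D$ is bounded, and by \eqref{eq:density} a constant number of samples is $\epsilon_0$-dense in $\CT$ with probability $0.9$. Fix an $\epsilon_0$-dense lattice. Return the lattice points $y$ for which every lattice point in $B(y,\sigma)$ is within $3\epsilon_0$ of a sample. All $y$ with $\dist(y,M)\le\epsilon_0$ are returned. Conversely, let $y$ be returned and put $r=\dist(y,M)\le\sigma+3\epsilon_0$. On the normal ray through $y$, consider the point at distance $(r+\sigma-\epsilon_0)\wedge\sigma'$ from $M$. It is within $\epsilon_0$ of a lattice point of $B(y,\sigma)$, hence within $4\epsilon_0$ of $\CT$. This forces $r\le5\epsilon_0$.

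\paragraph{Halving the error.}
Let $\dH(M',M)\le\eta$, where $\eta$ is below a small constant. For each point of $M'$, compute $T$ by Lemma \ref{lem:geo}(d). Shift the point along an $\epsilon_1\eta$-dense grid in the ball of radius $\eta$ in $T$, where $\epsilon_1$ is a small constant. Each shifted point $a$ gives a $C\sqrt\eta$-chart $(a,T)$, and the points $\Phi(0)$ of all these charts are $2\epsilon_1\eta$-dense in $M$. It is enough to estimate each $\Phi(0)$ within $C\epsilon_1\eta$ with probability $0.7$, where $C$ does not depend on $\epsilon_1$.

Put $\xi=\epsilon_1\eta/\sqrt k$ and $\lambda=\xi/\sqrt\eta$, and draw $C_3k/(\xi\lambda^d)$ samples. Let $T'$ be a subspace with $\|P_{T'}-P_T\|\le C\sqrt\eta$. Passing to the chart $(a,T')$ moves $\Phi(0)$ by at most $C\eta^{3/2}$. In this chart, compute the smallest ball that contains the $z$-coordinates of the samples with $|u|\le\lambda$ and $|z|\le\sigma'$.

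\emph{A small ball has an accurate center.} For $|u|\le\lambda$ we have $|\phi(u)-\phi(0)|\le C\xi$. Write $w=z-\phi(u)$. The shell $\{|u|\le\lambda,\ \sigma-\xi\le|w|\le\sigma\}$ lies in $\CT$. By \eqref{eq:density} it has probability at least $c\xi\lambda^d$, and the conditional law on it is comparable to the uniform one. For each unit vector $e$, the halfspace $\ip we\ge c/\sqrt k$ has conditional probability at least $c$. By (R4), with probability $0.9$ all these halfspaces contain a sample from the shell, provided $C_3$ is large. Suppose that the ball has center $\phi(0)+b$ and radius at most $\sigma+C\xi$. Taking $e=-b/|b|$ gives
\[
(\sigma+C\xi)^2\ge|w-b|^2\ge(\sigma-\xi)^2+2c|b|/\sqrt k,\qquad\text{so that}\qquad|b|\le C\epsilon_1\eta.
\]

\emph{Some $T'$ gives a small ball.} Let $q=\Phi(0)$ and $\zeta=z-\phi(0)$, and let $B$ be the restriction of $P_q$ to $T'^\perp$. Then $B$ has rank at most $d$ and norm at most $C\sqrt\eta$. By Lemma \ref{lem:geo}(a), the selected samples satisfy
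\begin{equation}\label{eq:hourglass}
|\zeta|^2\le\sigma_1^2+C_1|B\zeta|^2,\qquad\sigma_1^2=\sigma^2+C_1\lambda^2\le\sigma^2+C_1\xi.
\end{equation}
Take $T'=T$. A selected sample with $|\zeta|^2>\sigma_1^2+C_1\xi$ has a direction $\nu=\zeta/|\zeta|$ with $|B\nu|^2>\xi$, and $\sigma_1<|\zeta|\le\sigma_1(1-C_1|B\nu|^2)^{-1/2}$. For uniform $\nu$ we have $|B\nu|^2\le C\eta Z/k$, where $Z/k$ is the squared norm of a projection of $\nu$ of rank at most $d$, and $\E e^{Z/4}\le C$. Also $(\sigma_1/\sigma)^k\le C$, because $k\lambda^2\le\eta$. By \eqref{eq:density} and polar coordinates, a sample is of this kind with probability at most
\[
C\lambda^d\,\E\big[(1-C_1|B\nu|^2)^{-k/2}-1;\ |B\nu|^2>\xi\big]\le C\lambda^d\eta\,\E\big[Ze^{C\eta Z};\ Z\ge c\epsilon_1\sqrt k\big]\le C\lambda^d\eta\, e^{-c\epsilon_1\sqrt k}.
\]
The expected number of such samples is at most $CC_3\epsilon_1^{-1}k^{3/2}e^{-c\epsilon_1\sqrt k}$. This is below $0.1$ once $k$ exceeds a constant $k_0$. If there is no such sample, the radius is at most $\sigma+C\xi$.

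If $k\le k_0$, let $T'$ range over a $\sqrt\xi$-net of the subspaces within $C\sqrt\eta$ of $T$, and keep the smallest of the resulting balls. The net has constant size, so after enlarging $C_3$ the halfspace property holds for all its members with probability $0.9$. One member has $\|B\|\le\sqrt\xi+C\eta\le2\sqrt\xi$. For this member, \eqref{eq:hourglass} gives a radius of at most $\sigma+C\xi$.

In both cases the center is within $C\epsilon_1\eta$ of the target with probability $0.8$. The constants are chosen in the order $\epsilon_1,C_3,k_0$, then the upper bound on $\eta$, then $\epsilon_0$ and $k_1$. We halve $O(L)$ times, with fresh samples and the median trick. Each round multiplies the number of points by a constant, so this number stays below $N^C$. Each batch has size at most $Ck^C\eta^{-1-d/2}$. \qed

\subsection{Local analysis: proof of Proposition \ref{prop:refine}}

Put $\epsilon=c_*/L$ and $\kappa=\epsilon/k$. The constant $c_*$ is chosen at the end, and no constant $C$ below depends on it. Lemma \ref{lem:weights} provides a moderate $\Gamma$, and we set $h=H\sqrt{\Gamma/\epsilon}$. Then $\Omega$ is taken large in terms of all these quantities, and $A$ last. Each bound on a sample average fails with probability at most an arbitrarily large negative power of $N$, and we use $N^C$ such bounds.

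We write
\[
\delta=\phi-\hat\phi,\qquad\varrho=\rho\circ\Phi,\qquad e_r=\eta\wedge r\alpha.
\]
On $B(CR)$, Lemma \ref{lem:geo}(b) gives $|\phi|\le CR^2$, $\|\nabla\phi\|\le CR$ and $\|\nabla^2\phi\|\le1+CR$. The first two derivatives of $\varrho$ are bounded by $C$. From \eqref{eq:adm},
\begin{equation}\label{eq:cons}
\alpha\le\kappa H,\qquad\eta\le\kappa H^2,\qquad\alpha\ge\Omega H^3\ge CR^3,\qquad e_r\ge r\eta/H\ \text{ for }r\le H.
\end{equation}

\paragraph{Weights and kernels.}
For distinct positive nodes $s_0,\dots,s_{m-1}$, let $c_i=\prod_{j\ne i}s_j/(s_j-s_i)$ be the Lagrange coefficients for extrapolation to $0$. Define $\chi:\R^k\to\R^k$ by
\[
\chi(z)=(k+2)\sum_ic_i\,\frac z{s_i^2}\,\frac{\ind\{|z|\le s_i\}}{\omega_ks_i^k}.
\]

\begin{lemma}\label{lem:weights}
Let $C_0\ge1$ be a constant. There are $m$ with $2\le m\le2+\log(1/\epsilon)$, a number $s\le\sigma(1-\frac1{2k})$, and nodes in $[s/2,s]$, such that
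\[
(C_0s\mu)^{m-1}\le\epsilon\quad\text{for }\mu=1\wedge\sqrt{m/k},\qquad\text{and}\qquad\omega_k\sigma^k|\chi|\le\Gamma:=Ck^2\epsilon^{-C}.
\]
\end{lemma}

\begin{proof}
For each $m\ge2$ let $s$ be the smaller of $\sigma(1-\frac1{2k})$ and $\sqrt{k/m}/(eC_0)$. Then $C_0s\mu\le1/e$. Take the least $m\geq 2$ with $(C_0s\mu)^{m-1}\le\epsilon$. It satisfies $m\le2+\log(1/\epsilon)$. If $m\ge3$, minimality gives $(C_0\sqrt{(m-1)/k})^{m-2}>\epsilon$. In all cases, therefore, $(k/m)^{m-2}\le C_0^{2m}\epsilon^{-2}$.

Let $s_i=s(1-i/(k+2m))$. Then
\[
\sum_i|c_i|\le\frac{(2(k+2m))^{m-1}}{(m-1)!}\le C^m(1+k/m)^{m-1}\le C^mk\epsilon^{-2}.
\]
Moreover $(s/s_i)^k\le e^{2m}$ and $1/s_i\le C\sqrt m$. Finally $(\sigma/s)^k\le2\vee(e^2C_0^2m/k)^{k/2}\le C^m$. Multiply these bounds and use $C^m\le C\epsilon^{-C}$.
\end{proof}

Let $\mathsf b$ be a smooth radial probability density supported in the unit ball of $\R^d$. For a kernel $K$, write $K_r=r^{-d}K(\cdot/r)$. As in \cite[Section 1.3]{Hor}, let $K$ be the convolution of $\mathsf b_{1/2}$ with $m$ copies of $\mathsf b_{1/(2m)}$. Let $G$ be the Newton potential of $K_{1/2}-K$, so that $\Delta G=K_{1/2}-K$. The right-hand side is radial and has mean zero, so $G$ vanishes outside the unit ball. Placing one derivative on each small factor gives
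\begin{equation}\label{eq:kernel}
\|\nabla^jK\|_\infty+\|\nabla^jG\|_\infty\le C,\qquad\|\nabla^{m+j}G\|_\infty\le(Cm)^m,\qquad0\le j\le3.
\end{equation}
For a test function $F$ we use the scaling $F^r=r^{2-d}F(\cdot/r)$. Thus $\Delta G^r=K_{r/2}-K_r$.

\paragraph{Linear statistics.}
Let $C_2=70/(1-\sigma^{3/4})$. Fix $t_0\in B(R'-C_2h)$ and $\alpha/32\le r\le h$, and put $E=\nabla\hat\phi(t_0)$. Let $F$ be supported in the unit ball, with derivatives up to order two bounded by $C$. Let $\vartheta$ be a scalar or vector weight supported in $|z|\le\sigma(1-\frac1{2k})$, with $\omega_k\sigma^k|\vartheta|\le\gamma$. Note that $\int|\vartheta|\le\gamma$. Define
\begin{align*}
S&=\frac{\omega_k\sigma^k}n\sum_{i=1}^n\vartheta(z_i)\,F^r(u_i+E^\top z_i-t_0),\\
\CF(\psi,p)&=\int_{B(t_0,C_2r)}\int\vartheta(z)\,F^r\big(t-t_0-(\nabla\psi(t)-E)^\top z\big)\,p(t)\,dz\,dt.
\end{align*}
For $\lambda\in[0,1]$ put $\psi_\lambda=\hat\phi+\lambda\delta$ and $v_\lambda=\nabla\psi_\lambda-E$. Also put $\delta_0=\delta-\delta(t_0)$ and
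\[
\Theta_{\lambda,t}(z)=\operatorname{tr}\Big[\nabla^2F^r\big(t-t_0-v_\lambda(t)^\top z\big)\big(I-\nabla^2\ip{\psi_\lambda}z(t)\big)\Big].
\]
On $B(t_0,C_2r)$ we have $\|v_\lambda\|\le Cr$, $|\delta_0|\le Ce_r$ and $|\Theta_{\lambda,t}(z)|\le Cr^{-d}$ for $|z|\le 1$.

\begin{lemma}\label{lem:linear}
We have
\begin{align}
|S-\CF(\phi,\varrho)|&\le C\gamma\big(rR^3+\sqrt{kL}\,r^2(nr^d)^{-1/2}\big),\label{eq:stat}\\
\CF(\phi,\varrho)-\CF(\hat\phi,\varrho)&=\varrho(t_0)\int_0^1\!\!\iint\vartheta(z)\ip{\delta_0(t)}z\,\Theta_{\lambda,t}(z)\,dz\,dt\,d\lambda+O(\gamma re_r).\label{eq:parts}
\end{align}
In particular, the left-hand side of \eqref{eq:parts} is $O(\gamma e_r)$.
\end{lemma}

\begin{proof}
If a sample contributes to $S$, then $|u|\le CR$. By Lemma \ref{lem:geo}(c), $V=\Phi(t)$ with $|t|\le CR$. The normal space at $\Phi(t)$ consists of the vectors $(-\nabla\phi(t)^\top w,w)$. Hence $z=\phi(t)+w$ and $u=t-\nabla\phi(t)^\top(z-\phi(t))$, which gives
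\[
u+E^\top z-t_0=t-t_0-v_1(t)^\top z+\nabla\phi(t)^\top\phi(t).
\]
The last term is at most $CR^3\le\alpha$. For all $\lambda$ and $|z|\le\sigma$ we have $|v_\lambda(t)^\top z|\le\sigma^{3/4}|t-t_0|+\alpha$. So a sample contributes only if $|t-t_0|<C_2r$, and the integrand of $\CF(\psi_\lambda,\cdot)$ vanishes near the boundary of $B(t_0,C_2r)$.

The volume elements of $M$ and of its normal space both equal $\det(I+\nabla\phi^\top\nabla\phi)^{1/2}$. Thus $(t,z)$ has density
\[
\varrho(t)\det(I+\nabla\phi^\top\nabla\phi)/(\omega_k\sigma^k)
\]
on the set $|w|^2+|\nabla\phi^\top w|^2\le\sigma^2$. This set contains the support of $\vartheta$, because $CR^2\le\sigma/(2k)$. Dropping the determinant, which is $1+O(R^2)$, and the shift $\nabla\phi^\top\phi$ changes $\E S$ by at most $C\gamma(r^2R^2+rR^3)$. What remains is $\CF(\phi,\varrho)$. The terms averaged in $S$ are bounded by $C\gamma r^{2-d}$ and are nonzero with probability at most $Cr^d$, and $nr^d\ge L$. Applying (R5) to each coordinate proves \eqref{eq:stat}.

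For \eqref{eq:parts}, put $y=t-t_0-v_\lambda(t)^\top z$. Then $\partial_\lambda F^r(y)=-\nabla F^r(y)\cdot\nabla_t\ip{\delta_0}z$. Integration by parts in $t$ gives
\[
\partial_\lambda\CF(\psi_\lambda,\varrho)=\iint\vartheta(z)\ip{\delta_0}z\big(\varrho\,\Theta_{\lambda,t}(z)+\nabla\varrho\cdot\nabla F^r(y)\big)\,dz\,dt.
\]
It remains to use $|\varrho-\varrho(t_0)|\le Cr$ and $|\nabla F^r|\le Cr^{1-d}$.
\end{proof}

\paragraph{The density along $M$.}
\begin{lemma}\label{lem:density}
One can compute an affine function $\hat\varrho$ with $|\hat\varrho-\varrho|\le C\epsilon\eta/(\Gamma H^2)$ on $B(t_0,C_2h)$.
\end{lemma}

\begin{proof}
Take $r=h$. Let $\vartheta$ be the uniform probability density on the ball of radius $\sigma(1-\frac1{2k})\wedge c_2\sqrt k$, so that $\gamma\le C$. Use the test functions $K,-\partial_1K,\dots,-\partial_dK$, and call the resulting objects $S_i$ and $\CF_i$, $0\le i\le d$.

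Let $p(t)=b_0+\sum_ib_i(t-t_0)_i/h$. If $z$ were $0$ in the integrand, $h^{-2}\CF_i(\hat\phi,p)$ would equal $b_i$. Since $\int\vartheta(z)|v_0(t)^\top z|\,dz\le Cc_2h$, it equals $b_i+O(c_2|b|)$. For a small constant $c_2$, the equations $\CF_i(\hat\phi,\hat\varrho)=S_i$ therefore form a linear system whose matrix, divided by $h^2$, is within $1/2$ of the identity.

The affine Taylor polynomial of $\varrho$ at $t_0$ is within $Ch^2$ of $\varrho$. By Lemma \ref{lem:linear}, it solves the rescaled system up to an error
\[
C\big(\eta/h^2+R^3/h+\sqrt{kL}\,(nh^d)^{-1/2}+h^2\big).
\]
As $nH^d=H^{-4}$, the last three terms are at most a moderate multiple of $H^2$. They are dominated by the first, because $\eta\ge\Omega H^4$. Finally, $\eta/h^2=\epsilon\eta/(\Gamma H^2)$.
\end{proof}

By \eqref{eq:cons}, $\hat\varrho(t_0)=\varrho(t_0)(1+O(\epsilon))$.

\paragraph{Fine scales from the interior of the tube.}
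Let $\mathsf d_r=(K_{r/2}-K_r)*\phi$. With $F=G$ and $\vartheta=\chi$, set
\[
\hat{\mathsf d}_r(t_0)=(K_{r/2}-K_r)*\hat\phi(t_0)+\frac{S-\CF(\hat\phi,\hat\varrho)}{\hat\varrho(t_0)}.
\]

\begin{lemma}\label{lem:detail}
For $\alpha/32\le r\le H$ we have $|\hat{\mathsf d}_r(t_0)-\mathsf d_r(t_0)|\le C\epsilon e_r$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and $t$, and write $\Theta=\Theta_{\lambda,t}$, $v=v_\lambda(t)$ and $\delta_0=\delta_0(t)$. Let $U$ be uniform on the unit ball of $\R^k$, so that $\E UU^\top=I/(k+2)$. Put
\[
\mathsf f(x)=(k+2)\,\E\big[U\ip{\delta_0}U\,\Theta(xU)\big],\qquad0\le x\le s.
\]
Then
\[
\int\chi(z)\ip{\delta_0}z\Theta(z)\,dz=\sum_ic_i\mathsf f(s_i),\qquad\mathsf f(0)=\delta_0\,\Delta G^r(t-t_0).
\]
By the remainder formula for Lagrange interpolation, applied in each direction, these two vectors differ by at most $s^m\sup|\mathsf f^{(m)}|/m!$.

The second factor in the definition of $\Theta$ is affine in $z$. So \eqref{eq:kernel} gives
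\[
|\partial_x^m\Theta(xU)|\le r^{-d}(Cm)^m\Big[\big(|v^\top U|/r\big)^m+m\big(|v^\top U|/r\big)^{m-1}\Big].
\]
The matrix $v$ has rank at most $d$ and norm at most $Cr$, so $|v^\top U|/r$ has $L^{2m}$ norm at most $C\mu$. For a unit vector $e$, the variable $(k+2)\ip Ue\ip{\delta_0}U$ has $L^2$ norm at most $\sqrt3|\delta_0|$. By Cauchy--Schwarz and $m^m\le e^mm!$,
\[
\frac{s^m}{m!}\sup|\mathsf f^{(m)}|\le|\delta_0|\,r^{-d}C^ms^m\mu^{m-1}\le|\delta_0|\,r^{-d}(C_0s\mu)^{m-1}\le\epsilon|\delta_0|\,r^{-d}.
\]
This fixes $C_0$, which does not depend on $m$ or $k$. Insert the bound into \eqref{eq:parts}, and use $\int\Delta G^r=0$ and $\Gamma H\le\epsilon$. We get
\[
\CF(\phi,\varrho)-\CF(\hat\phi,\varrho)=\varrho(t_0)\,(K_{r/2}-K_r)*\delta(t_0)+O(\epsilon e_r),
\]
and the main term is $O(e_r)$.

It remains to check that the other errors are $O(\epsilon e_r)$. By Lemma \ref{lem:density} and \eqref{eq:cons}, replacing $\varrho$ by $\hat\varrho$ in $\CF$ costs $C\epsilon\eta r^2/H^2\le C\epsilon e_r$. The first term of \eqref{eq:stat} is at most $\epsilon r\eta/H\le\epsilon e_r$, because $\eta\ge\Omega H^4$.

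For the second term of \eqref{eq:stat}, the ratio $r^2(nr^d)^{-1/2}/e_r$ is the maximum of two monomials in $r$. It is therefore largest at an endpoint of the range of $r$. At $r=H$ it equals $H^4/\eta\le1/\Omega$. At $r=\alpha/32$ it is at most $C(n\alpha^d)^{-1/2}\le C\Omega^{-1/2}$. Both values are below $\epsilon/(\Gamma\sqrt{kL})$ for large $\Omega$.
\end{proof}

\paragraph{The coarse scale from the edge of the tube.}
Let $\hat\Phi(t)=(t,\hat\phi(t))$. If $x=(u,z)$ has $|z|\le\sigma'$, then $t'\mapsto|x-\hat\Phi(t')|^2$ is strongly convex. Indeed, half of its Hessian is at least $1-\sigma^{-1/4}(\sigma'+CR^2)\ge c$. Let $\hat t(x)$ be its minimizer on $B(t_0,3H)$, and let $\hat r(x)=|x-\hat\Phi(\hat t(x))|$. Define
\[
\Psi(x)=z\,K_H(\hat t(x)-t_0)\,\ind\{\hat r(x)>\sigma-2\eta,\ |z|\le\sigma'\},\qquad
\hat{\mathsf c}(t_0)=K_H*\hat\phi(t_0)+\frac1{n\hat\varrho(t_0)}\sum_{i=1}^n\Psi(X_i).
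\]

\begin{lemma}\label{lem:edge}
We have $|\hat{\mathsf c}(t_0)-K_H*\phi(t_0)|\le C\epsilon\eta$.
\end{lemma}

\begin{proof}
If $\Psi(X)\ne0$, then $\hat t$ is an interior critical point, so $|u|\le CR$. By Lemma \ref{lem:geo}(c), $V=\Phi(t)$ with $|t|\le CR$. The function $|X-\Phi(\cdot)|^2$ is strongly convex on $B(CR)$, and its gradient is $0$ at $t$ and $O(\alpha)$ at $\hat t$. Hence $|t-t_0|\le H+C\alpha\le2H$.

Conversely, let $V=\Phi(t)$ with $|t-t_0|\le2H$. Then $|z|\le\sigma'$, and $|X-\hat\Phi(\cdot)|^2$ has gradient $O(\alpha)$ at $t$. Strong convexity gives
\[
|\hat t-t|\le C\alpha,\qquad\hat r^2=|X-\hat\Phi(t)|^2+O(\alpha^2)=|W+(0,\delta(t))|^2+O(\alpha^2).
\]
Let $\nu'$ be the $z$-part of $\nu=W/|W|$. If $|W|\le\sigma/2$, then $\Psi=0$. Otherwise
\[\hat r=|W|+\ip{\nu'}{\delta(t)}+O(\alpha^2+\eta^2).\]
Given $(t,\nu)$ we have $\PP(|W|>\sigma-x)=kx/\sigma+O(k^2x^2)$ for $x\ge0$. Therefore
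\[
\PP(\hat r>\sigma-2\eta\mid t,\nu)=\frac k\sigma\big(2\eta+\ip{\nu'}{\delta(t)}\big)+O(k\alpha^2+k^2\eta^2).
\]
On this event, $z=\sigma\nu'+O(R^2)$ and $K_H(\hat t-t_0)=K_H(t-t_0)+O(\alpha H^{-d-1})$. Given $t$, we have $\E\nu'=0$ and $k\,\E\nu'\nu'^\top=(I+\nabla\phi\nabla\phi^\top)^{-1}=I+O(R^2)$. The density of $t$ is $\varrho(t_0)+O(R)$. Integrating over $\nu$ and $t$,
\[
\E\Psi(X)=\varrho(t_0)\,K_H*\delta(t_0)+O\big(k\eta R+k\eta\alpha/H+k\alpha^2+k^2\eta^2\big).
\]
The error is $O(\epsilon\eta)$, since $\alpha\le\kappa H$, $\alpha^2\le\kappa\eta$ and $k\kappa=\epsilon$.

Finally, $|\Psi|\le CH^{-d}$ and $\PP(\Psi\ne0)\le Ck\eta H^d$. By (R5) and $nH^d=H^{-4}$, the sample average deviates from its mean by at most $Ck\sqrt{L\eta H^4}+C\sqrt kLH^4$. This is below $\epsilon\eta$ because $\eta\ge\Omega H^4$.
\end{proof}

\paragraph{The new pilot.}
Choose $\ell\in(\alpha/32,\alpha/16]$ with $H/\ell$ a power of two, and let $r$ run over $H,H/2,\dots,2\ell$. There are at most $CL$ such scales. Compute $\hat{\mathsf c}$ and $\hat{\mathsf d}_r$ on a grid of mesh $N^{-2}$, and extend them to be piecewise constant. Their targets are $C$-Lipschitz and $\epsilon e_r\ge N^{-2}$, so Lemmas \ref{lem:detail} and \ref{lem:edge} hold at every point. With $C_*=C_2+2$, define on $B(R'-C_*h)$
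\[
\tilde\phi=K_H*\hat{\mathsf c}+\sum_r(K_{r/2}+K_r)*\hat{\mathsf d}_r.
\]
With exact inputs the sum telescopes to $K_\ell*K_\ell*\phi$. That function has error at most $C\ell^2$, gradient error at most $4\ell$, and Hessian at most $1+CR$. Since $\|\nabla^jK_r\|_{L^1}\le Cr^{-j}$ for $j\le2$, we obtain
\begin{align*}
|\tilde\phi-\phi|&\le C\alpha^2+C\epsilon\eta+C\epsilon\sum_re_r\le C\epsilon L\eta,\\
\|\nabla\tilde\phi-\nabla\phi\|&\le\alpha/4+C\epsilon\eta/H+C\epsilon\sum_re_r/r\le\alpha/4+C\epsilon L\alpha,\\
\|\nabla^2\tilde\phi\|&\le1+CR+C\epsilon\eta/H^2+C\epsilon\sum_r\alpha/r\le1+CR+C\epsilon.
\end{align*}
As $\epsilon L=c_*$, a small $c_*$ makes $\tilde\phi$ an $(\eta/2,\alpha/2)$-pilot.

All tolerances above exceed $N^{-C}$, so numerical accuracy $N^{-C}$ is enough. The kernels and convolutions live in dimension $d$ and can be tabulated on a grid of size $N^C$. The weights $\vartheta$ are explicit combinations of uniform laws on balls, multiplied by $1$ or $z$. So $\CF(\hat\phi,\cdot)$ can be evaluated by Monte Carlo with $N^C$ draws. The total cost is $N^C$. \qed

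\subsection{Lower bounds: proof of Theorem \ref{thm:lower}}

In this section constants may depend on $D$. Let $M_0\subset\R^{d+1}\subset\R^D$ be the boundary of a smooth convex body with a flat face. Dilate it so that it has reach at least $4$ and $M_0\cap B(3)$ is the disc $\{z=0,\ |u|\le3\}$. Its volume and diameter depend only on $d$.

Let $\psi$ be smooth and supported in the unit ball of $\R^d$, with $\psi(0)=0$ and $\nabla\psi(0)\ne0$. Let $\zeta$ be smooth and supported in the unit ball of $\R^k$, with $\zeta(0)=1$. Fix a unit vector $e\in\R^k$. For small $h$ and $\eta\le ch^2$, let $M_1$ be the image of $M_0$ under
\[
\Xi(u,z)=\big(u,\ z+\eta\,\psi(u/h)\,\zeta(z)\,e\big).
\]
Then $\|\nabla\Xi-I\|\le C\eta/h$ and $\|\nabla^2\Xi\|\le C\eta/h^2$. By (R3), $M_1$ has reach at least $1$. We have $\dH(M_0,M_1)\ge c\eta$, and the tangent spaces at the common point $0$ differ by at least $c\eta/h$. With constant $\rho$, both models belong to $\CQ$ if $\Lambda\ge\Lambda_0(d)$.

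Let $q_0,q_1$ be the two densities, and put $\bar q_i=\omega_k\sigma^k\operatorname{vol}(M_i)\,q_i$. By \eqref{eq:density}, $\bar q_i=1/\det(I-S)$ on the $i$-th tube. The normal balls over the modified region lie in $Z=\{|u|\le2h,\ |z|\le1\}$, and all other normal balls are common to both manifolds. So $\bar q_0=\bar q_1$ outside $Z$. Inside $Z$, both functions are bounded, vanish for $|z|>\sigma+C\eta$, and equal $1+O(\eta/h^2)$ for $|z|<\sigma-C\eta$. Normalizing two vectors of $L^2$ increases their distance by at most a factor of $2$ divided by the norm of the first. Therefore
\begin{equation}\label{eq:hellinger}
\int(\sqrt{q_0}-\sqrt{q_1})^2\le C\int(\sqrt{\bar q_0}-\sqrt{\bar q_1})^2\le Ch^d\Big(\frac{\eta^2}{h^4}+\eta\Big).
\end{equation}
The first term on the right comes from the determinant. It is absent for uniform distributions on tubes.

The right-hand side of \eqref{eq:hellinger} is at most $1/(4N)$ for each of the choices
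\[
h=N^{-1/(d+4)},\quad\eta=ch^4\qquad\text{and}\qquad h=N^{-1/d},\quad\eta=ch^2,
\]
with $c$ small. By (R6), the two minimax risks are at least $c\eta$ and $c\eta/h$ for either choice. \qed

\subsection{Referenced results}\label{sec:ref}
In (R1) and (R2), $M$ satisfies (A1).
\begin{enumerate}[label=(R\arabic*)]
\item \cite[Theorems 4.8 and 4.18]{Fed}. For $p,q\in M$ we have $\dist(q-p,T_pM)\le|q-p|^2/2$. If $w\perp T_pM$ and $|w|<1$, then $\pi(p+w)=p$. For $r<1$, the map $\pi$ is $(1-r)^{-1}$-Lipschitz on $\{\dist(\cdot,M)\le r\}$.
\item \cite[Propositions 6.1 and 6.3]{NSW}. The second fundamental form has norm at most $1$. If $|p-q|\le1/2$, the geodesic distance from $p$ to $q$ is at most $2|p-q|$. Consequently $\|P_p-P_q\|\le C|p-q|$.
\item \cite[Theorem 4.19]{Fed}. Let $\Xi$ be a diffeomorphism of $\R^D$ such that $\Xi$, $\Xi^{-1}$ and $\nabla\Xi$ have Lipschitz constants $l_1,l_2,l_3$. It maps a set of reach at least $\tau$ to a set of reach at least $(l_1/\tau+l_3)^{-1}l_2^{-2}$.
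\item \cite{HW}. For $p,p'\in(0,1)$ there is a constant $C(p,p')$ with the following property. With probability at least $1-p'$, a set of $C(p,p')k$ independent samples in $\R^k$ meets every halfspace of probability at least $p$.
\item Bernstein's inequality. Consider $n$ iid real variables that are bounded by $b$ and nonzero with probability at most $p$. With probability at least $1-2e^{-x}$, their average is within $Cb(\sqrt{px/n}+x/n)$ of its mean.
\item Le Cam's method \cite[Chapter 2]{Tsy}. Suppose that $\int(\sqrt{q_0}-\sqrt{q_1})^2\le1/(4N)$ and that the two targets are at distance $\Delta$. Then every estimator based on $N$ samples has expected error at least $\Delta/8$ under one of the two laws.
\end{enumerate}

\end{document}
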